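\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}

\title{Dynamical convexity from one elliptic orbit via Clarke duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A star-shaped hypersurface in $\C^n$ with finitely many simple closed
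characteristics is conjectured to be dynamically convex. In the
non-degenerate case we prove this whenever there is one elliptic orbit
whose rotation numbers satisfy no resonance with nonnegative
coefficients. This condition is also necessary. We deduce the
$n$-or-$\infty$ conjecture, with no convexity, symmetry or index
assumption, for non-degenerate hypersurfaces carrying a non-resonant
elliptic orbit. The proof uses the equivariant topology of the
sublevels of a polygonal Clarke functional, with coefficients in $\F_p$
for a large prime $p$. A nonzero product at period $pt$ forces a nonzero
product at period $t$, and this makes an iterate of the elliptic orbit
invertible.
\end{abstract}

\tableofcontents

\section{Introduction}

An irrational ellipsoid in $\C^n$ has exactly $n$ simple closed
characteristics. The $n$-or-$\infty$ conjecture predicts that the smooth
boundary $\Sigma$ of any star-shaped domain has either $n$ or infinitely
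many; see \cite{CGG24}. Throughout the paper $n\geq2$ and $\Sigma$ is
\emph{non-degenerate}: no closed characteristic, simple or iterated, has
$1$ as an eigenvalue of its linearized return map.

For $n=2$ the conjecture is known \cite{CGHP}. For larger $n$, the sharp
results restrict the Conley--Zehnder indices $\mu$ of all orbits. The
main such restriction is \emph{dynamical convexity}, which means
$\mu\geq n+1$. The lower bound $n$ was proved by Long and Zhu for convex
hypersurfaces \cite{LZ} and by Gutt and Kang when $\mu\geq n-1$
\cite{GK}. Duan, Liu, Long, and Wang proved it when the mean indices are
nonzero and no good orbit has index $0$, nor index $\pm1$ if $n$ is odd
\cite{DLLW}. \c{C}ineli, Ginzburg, and G\"urel proved the whole
conjecture for dynamically convex hypersurfaces that are centrally
symmetric \cite{CGG24} or lie in $\C^3$ \cite{CGG26b}.

Their \emph{dynamical convexity conjecture} asserts that this hypothesis
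is automatic when there are finitely many simple orbits. As a step
towards it, they exclude orbits of negative mean index
\cite[Theorem~B]{CGG26a}. We show that the conjecture follows from a
condition on a single orbit.

Let $x$ be a simple elliptic closed characteristic, with Krein-positive
Floquet multipliers $e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_{n-1}}$.
Consider the relations
\begin{equation}\label{eq:relation}
 k_1\theta_1+\cdots+k_{n-1}\theta_{n-1}\in\Z,
 \qquad 0\neq(k_1,\ldots,k_{n-1})\in\Z^{n-1}.
\end{equation}
The orbit is \emph{non-resonant} if there is no such relation. We call it
\emph{definite} if there is none with all $k_j\geq0$. Almost every
rotation vector is non-resonant, and non-resonant orbits are definite.

\begin{theorem}\label{thm:main}
Suppose that $\Sigma$ is non-degenerate and has finitely many simple
closed characteristics. The following are equivalent.
\begin{enumerate}
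\item[(i)] $\Sigma$ is dynamically convex.
\item[(ii)] At least one of the integers $n-1$ and $n-2$ is not the index
of a good closed characteristic.
\item[(iii)] $\Sigma$ carries a definite closed characteristic.
\end{enumerate}
\end{theorem}

Thus a definite orbit, together with any orbit of index at most $n$,
forces infinitely many simple orbits. No twist condition is involved.
Combining Theorem~\ref{thm:main} with
\cite[Theorems~A and~B]{CGG24} and \cite{CGG26b} gives the following.

\begin{corollary}
A non-degenerate $\Sigma$ satisfying \textup{(ii)} or \textup{(iii)} has
at least $n$ simple closed characteristics. If $n=3$, or if $\Sigma$ is
centrally symmetric, it has exactly $n$ or infinitely many.
\end{corollary}

With a non-resonant orbit we obtain the dichotomy in every dimension.

\begin{theorem}\label{thm:nonresonant}
Let $n\geq3$. A non-degenerate star-shaped hypersurface in $\C^n$ with a
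non-resonant elliptic closed characteristic has exactly $n$ or infinitely
many simple closed characteristics. In the first case all of them are
elliptic. Their periods $A_1,\ldots,A_n$ have rationally independent
reciprocals, and their Floquet multipliers are those of the ellipsoid
$E(A_1,\ldots,A_n)$.
\end{theorem}

We do not prove that a definite orbit must exist, so both conjectures
remain open in general. By Theorem~\ref{thm:main}, this existence
statement is equivalent to the non-degenerate dynamical convexity
conjecture.

Our choice of model follows the approach of Deutsch \cite{Deutsch} to torsion
in symplectic capacities. There, filtered Floer groups are replaced by
the sublevels of Clarke's dual functional \cite{Clarke}. For ellipsoids
these are representation spheres whose weights are the covering
multiplicities, so coefficients in $\F_p$ single out the multiplicities
divisible by $p$. We use the same spaces in a polygonal form, which
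allows non-convex domains and negative periods. We choose the prime $p$
according to the multiplicities we wish to use.

The polygonal sublevel $X_t$ at period $t$ carries an action of $\Z/p$
with fixed set $X_{t/p}$, and concatenation gives products
$X_s\wedge X_t\to X_{s+t}$. If there are finitely many simple orbits,
the total Betti number $b(t)$ of $X_t$ is bounded. The Smith inequality
$b(pt)\geq b(t)$ is then an equality on arbitrarily long intervals. On
these intervals two things happen. Good iterates whose multiplicity is
prime to $p$ define homology classes. Moreover, if multiplication by a
class $f$ vanishes at period $t$, then inserting $p$ copies of $f$
vanishes at period $pt$.

Let $x$ be definite, of period one. For suitable integers $m\ll p$ and
$k,k'$, a local calculation shows that the product
\[
 x^{pk+m}\cdot\bigl(x^{-k}\cdot x^{k'}\bigr)^p
\]
is nonzero. Dividing the period by $p$, we find that multiplication by
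$x^{-k}$ is nonzero at period $k+m/p$. Its target lies at the small
period $m/p$, where the homology is spanned by the unit. Hence $x^{-k}$
is invertible up to a small shift. This forces $b(t)=1$ for all $t$,
and dynamical convexity follows.

Several ingredients have close antecedents. The polygonal functional is
a generating function of the kind used by Givental \cite{Givental} and,
with Smith theory, by Allais \cite{Allais}. The Floer-theoretic Smith
inequality is due to Seidel \cite{Seidel} and Shelukhin--Zhao \cite{ShZ}.
Its combination with a bound on bar lengths comes from Shelukhin
\cite{Shelukhin} and, for Reeb flows, from \cite{CGG24}. The bound on
$b(t)$ is the analogue of \cite[Theorem~C]{CGG26a}. The local product is
modeled on \cite{GH,CGG20}, and the insertion of $p$ copies of a class on
the quantum Steenrod operators of \cite{SW}. The new step is the descent
to an invertible class. We prove the properties of the polygonal model
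directly, so no comparison with Floer homology is needed.

\paragraph{Organization of the paper.}
Section~\ref{sec:indices} recalls the index formula and two known
results. Section~\ref{sec:clarke} constructs the sublevels and their
products, and Section~\ref{sec:smith} studies the action of $\Z/p$.
In Section~\ref{sec:convexity} we prove that (iii) implies (i).
Section~\ref{sec:gaps} completes the proof of Theorem~\ref{thm:main},
and Section~\ref{sec:nonresonant} proves Theorem~\ref{thm:nonresonant}.

\section{Indices and iterates}\label{sec:indices}

From now on $\Sigma$ has exactly $r<\infty$ simple closed
characteristics. We write $A_z$ for the period of a simple orbit $z$,
and $A_0$ for the shortest period. For $k\in\Z\setminus\{0\}$, the
iterate $z^k$ has signed period $kA_z$. Put
\[
 \cS=\{kA_z\mid z\text{ simple},\ k\in\Z\}.
\]
Braces denote fractional parts when applied to a number.

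\subsection{The iteration formula}

Let $e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_s}$ be the Krein-positive
multipliers of $z$ on the unit circle, listed with multiplicity. The
$\theta_j$ are irrational, $s\leq n-1$, and $z$ is elliptic exactly when
$s=n-1$. There is an integer $\ell$ such that
\begin{equation}\label{eq:iteration}
 \mu(z^k)=k\ell+\sum_{j=1}^{s}\bigl(2\lfloor k\theta_j\rfloor+1\bigr)
 \qquad(k\neq0);
\end{equation}
see \cite{Long}. The orbit $z$ is \emph{alternating} if $\ell$ is odd.
Even iterates of alternating orbits are \emph{bad}, and all other
iterates are \emph{good}. Elliptic orbits are not alternating. The mean
index $\hat\mu(z)=\ell+2\sum_j\theta_j$ satisfies
\begin{equation}\label{eq:mean}
 |\mu(z^k)-k\hat\mu(z)|<n-1.
\end{equation}
We use the shifted degree $\nu=\mu+1-n$. For an elliptic orbit it is the
even integer
\begin{equation}\label{eq:elliptic}
 \nu(x^k)=k\ell+2\sum_{j=1}^{n-1}\lfloor k\theta_j\rfloor.
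\end{equation}

\begin{lemma}\label{lem:definite}
Let $x$ be definite. For every sufficiently large prime $p$ and every
$\eta>0$, there is a constant $C$ such that every interval of length $C$
contains an integer $k$ with
\[
 p\nmid k,\qquad 0<\{k\theta_j\}<\eta\quad(1\leq j\leq n-1).
\]
\end{lemma}

\begin{proof}
Let $K$ be the closure of $\Z\theta$ in $(\R/\Z)^{n-1}$. Its Lie algebra
is the annihilator of the relations \eqref{eq:relation}. Their span is a
rational subspace, and it contains no nonzero vector with nonnegative
coordinates. By Gordan's theorem, the Lie algebra contains a vector with
all coordinates positive. The inequalities therefore define a nonempty
open subset of $K$. If $p$ does not divide the number of components of
$K$, translation by $(\theta,1)$ is minimal on $K\times\Z/p$. Visits to
a nonempty open set then have bounded gaps.
\end{proof}

\subsection{Two known results}

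The first result expresses the calculation of positive
$S^1$-equivariant symplectic homology; see \cite[Section~3]{GG}.

\begin{proposition}\label{prop:complex}
The good positive iterates, graded by $\mu$, form a basis of a chain
complex over $\Q$. Its homology is $\Q$ in degrees $n+1,n+3,\ldots$ and
zero otherwise.
\end{proposition}

The second is used only in Section~\ref{sec:nonresonant}. It combines
\cite[Theorem~A, Corollary~D and Theorem~E]{CGG24}, with Corollary~D
applied over $\F_2$.

\begin{proposition}\label{prop:CGG}
Suppose that $\Sigma$ is dynamically convex. Then exactly $n$ simple
orbits are not alternating, and distinct iterates have distinct periods.
The good positive iterates, ordered by period, have indices
$n+1,n+3,\ldots$.
\end{proposition}

\section{Clarke duality and polygon sublevels}\label{sec:clarke}

In this section and the next, $p$ is any odd prime and homology has
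coefficients in $\F_p$.

\subsection{The functional and its sublevels}

Write $\omega(u,v)=\langle iu,v\rangle$. Let $H$ be positively
two-homogeneous and equal to one on $\Sigma$, and let $\phi^t$ be the
flow of $i\nabla H$. On $\Sigma$ this is the Reeb flow. Fix a small
$a_*\in(0,A_0)$. For $|a|<a_*$, the map $\phi^a$ has a two-homogeneous
generating function $f_a$, which is $C^1$ and is smooth away from zero:
\begin{equation}\label{eq:generating}
 \phi^a(z)-z=i\nabla f_a(w),\qquad
 \partial_af_a(w)=H(z),\qquad
 w=\tfrac12\bigl(z+\phi^a(z)\bigr).
\end{equation}
We have $f_0=0$ and $f_{-a}=-f_a$.

A \emph{word} is a tuple $\ba=(a_1,\ldots,a_N)$ with $|a_k|<a_*$. Its
\emph{time} is $\tau(\ba)=\sum_ka_k$. On the vector space
\[
 E_N=\Bigl\{(w,\zeta)\in(\C^n)^N\times(\C^n)^N\Bigm|
       \textstyle\sum_k\zeta_k=0\Bigr\}
\]
define
\begin{equation}\label{eq:functional}
 F_\ba(w,\zeta)=\sum_k\bigl(\omega(w_k,\zeta_k)-f_{a_k}(w_k)\bigr)
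       -\frac12\sum_{j<k}\omega(\zeta_j,\zeta_k).
\end{equation}
The $\zeta_k=z_k-z_{k-1}$ are the edges of a closed polygon, defined up
to translation, and the last term subtracts its symplectic area. If the
$f_{a_k}$ are convex, maximizing over $w$ gives their Legendre
transforms, and hence Clarke's functional on polygons. Keeping the
variables $w$ removes the need for convexity.

Varying $w_k$ gives $\zeta_k=i\nabla f_{a_k}(w_k)$. Varying the vertices
shows that $w_k-\frac12(z_{k-1}+z_k)$ is independent of $k$, and we
translate the polygon to make it zero. Thus critical points are the
closed chains $z_k=\phi^{a_k}(z_{k-1})$, or equivalently the fixed points
of $\phi^{\tau(\ba)}$. The same calculation identifies the kernel of the
Hessian with the fixed space of $d\phi^{\tau(\ba)}$.

Suppose that $\tau(\ba)\neq0$. Each iterate of signed period $\tau(\ba)$
gives a cone over a circle of critical points, and there are no other
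nonzero critical points. All $w_k$ are nonzero there, so $F_\ba$ is
smooth nearby. By non-degeneracy these cones are Morse--Bott.

Let $X(\ba)$ be the one-point compactification of the cone
$\{F_\ba\leq0\}$, and put
\[
 \cH_\nu(\ba)=\widetilde H_{\nu+2nN}\bigl(X(\ba)\bigr).
\]
The space $X(\ba)$ is the suspension of the part of the unit sphere where
$F_\ba\leq0$. It is a compact finite-dimensional ANR, by the Morse--Bott
lemma. This also holds for the words $(0,\ldots,0)$, for which $F_\ba$ is
quadratic; these are the only words of time zero that we use. Increasing
a letter enlarges $X(\ba)$.

\subsection{Products}

Inserting one closed polygon at a vertex of another adds their areas,
and hence adds the values of \eqref{eq:functional}. In particular,
concatenation gives strictly associative maps
\[
 X(\ba)\wedge X(\bb)\longrightarrow X(\ba\bb),\qquad
 \cH_\nu(\ba)\otimes\cH_{\nu'}(\bb)\longrightarrow\cH_{\nu+\nu'}(\ba\bb).
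\]
For a single letter $a\geq0$, the cone is all of $E_1=\C^n$. We denote
its fundamental class by $1\in\cH_0(a)$.

\begin{lemma}\label{lem:unit}
Multiplication by $1\in\cH_0(0)$, on either side, is an isomorphism.
\end{lemma}

\begin{proof}
By cyclic symmetry it suffices to treat $\cH(\ba)\to\cH(\ba0)$. Write
$(w',\zeta')$ for the last pair of variables. Let $q\in E_N$ be obtained
by deleting this pair and replacing $\zeta_N$ with $\zeta_N+\zeta'$.
With $v=w'-w_N-\frac12\zeta_N$, we have
\[
 F_{\ba0}=F_\ba(q)+\omega(v,\zeta').
\]
The product is induced by the inclusion of
$\{F_\ba(q)\leq0,\ \zeta'=0\}$ in $\{F_{\ba0}\leq0\}$. The complements of
these two cones are open. Each projects onto
\[
 \{(q,\zeta')\mid F_\ba(q)>0\text{ or }\zeta'\neq0\}
\]
with nonempty convex fibers. The inclusion of complements is therefore a
homotopy equivalence, and Alexander duality gives the result.
\end{proof}

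\begin{lemma}\label{lem:betti}
For $t=\tau(\ba)\neq0$, the numbers $b_\nu(t)=\dim\cH_\nu(\ba)$ depend
only on $t$. They are right-continuous, and locally constant outside
$\cS$. Their sum $b(t)$ has the following properties.
\begin{enumerate}
\item[(a)] $b(-t)=b(t)$ for $t\notin\cS$.
\item[(b)] $b(t)=b_0(t)=1$ for $0<t<A_0$.
\end{enumerate}
Moreover, suppose that $0<\tau(\bd)<a_*$ and that
$[\tau(\bc),\tau(\bd\bc)]$ misses $\cS$. Then multiplication by any
nonzero class in $\cH(\bd)$ is an isomorphism $\cH(\bc)\to\cH(\bd\bc)$.
\end{lemma}

\begin{proof}
Along a path of words whose times avoid $\cS$, zero is a regular value
of $F_\ba$ on the unit sphere. The spaces $X(\ba)$ then form a trivial
bundle. If the path is increasing, the inclusions are homotopy
equivalences. Words of fixed length and time form a convex set, and
Lemma~\ref{lem:unit} allows us to change the length. This proves the
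first assertions outside $\cS$. In general $X(\ba)$ is the intersection
of the spaces for slightly larger words. Continuity of \v Cech
cohomology gives right-continuity.

Reversing the polygon turns $F_\ba$ into $-F_{(-a_N,\ldots,-a_1)}$, so
(a) follows from Alexander duality. A word with one letter gives (b).

For the last assertion, deform $\bd$ to $(\tau(\bd),0,\ldots,0)$ at fixed
time. The product is defined throughout this deformation. At its end,
the generator of $\cH(\bd)$ is a power of $1$. Multiplication by it is a
composition of the isomorphisms in Lemma~\ref{lem:unit} with an
inclusion that crosses no point of $\cS$.
\end{proof}

\subsection{Critical levels}

The Morse index on the critical cone of $z^k$ is
\begin{equation}\label{eq:index}
 2nN+\nu(z^k)-2.
\end{equation}
This is the usual identification of the Morse index of a generating
function with the Maslov index \cite{Viterbo,Theret}. We check the
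normalization. The Hessian is the form \eqref{eq:functional} for the
linear maps $d\phi^{a_k}$. For small positive rotations this form has
index $2nN$, and the Conley--Zehnder index is $n$. Both indices change by
the signature of the crossing form when the product acquires the
eigenvalue $1$. The plane spanned by the radial and Reeb directions is
fixed and contributes $-1$ to the lower semicontinuous index. The Morse
index is therefore $2nN-n+\mu(z^k)-1$.

A word of time $t\neq0$ is \emph{adapted} if its letters are equal and
its length is divisible by $p$, and by $2k$ for every iterate $z^k$ of
signed period $t$.

\begin{lemma}\label{lem:local}
Let $\tau(\ba)=t\neq0$, and obtain $\ba'$ by slightly decreasing some
letters. The homology of $(X(\ba),X(\ba'))$ is a direct sum over the
iterates $z^k$ of signed period $t$. Each summand is either zero or has
a basis $\check z^k,\hat z^k$, in degrees $\nu(z^k)-1$ and $\nu(z^k)$.
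If $\ba$ is adapted, the summand is nonzero exactly when $z^k$ is good.
\end{lemma}

\begin{proof}
By \eqref{eq:generating}, $F_\ba$ is strictly decreasing in each letter
near the critical circles in the unit sphere. Morse--Bott theory gives
one summand for each circle. It is the homology of the suspended Thom
space of the negative bundle. It vanishes if that bundle is not
orientable, and otherwise \eqref{eq:index} gives the stated degrees.

Suppose that $\ba$ is adapted. Write $N=|k|N'$, so that $N'$ is even.
The cyclic shift $g$ rotates the circle by $1/N'$ of a turn. On the
orientation lines, $g$ is parallel transport multiplied by a constant
sign. Hence $g^{N'}$ acts by the monodromy. On the other hand, $g^{N'}$
acts orthogonally on each negative space, and its fixed subspace is the
negative space of $z^{\pm1}$ for the subword of length $N'$. By
\eqref{eq:index}, its determinant is $(-1)^{\mu(z^k)-\mu(z)}$. This is
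$1$ exactly when $z^k$ is good.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is $t_*>0$, independent of $p$, such that for $t>t_*$
\[
 b_\nu(t)\leq\#\bigl\{z^k\bigm|t-t_*<kA_z\leq t,\quad
                   \nu(z^k)\in\{\nu,\nu+1\}\bigr\}.
\]
In particular, $B=\max_{t>0}b(t)$ is finite.
\end{lemma}

\begin{proof}
Fix $a\in(0,a_*)$ and $\kappa>0$ with $f_a(w)\geq\kappa|w|^2$. Let $\bc$
consist of $N$ copies of $a$. Let $Q$ be the quadratic form obtained from
$F_\bc$ by replacing $f_a$ with $\kappa|w|^2$. Then
$F_\bc\leq Q\leq F_{0^N}$. The form $Q$ is negative definite in the $2nN$
variables $w$, and its maximum over $w$ is
\[
 \frac1{4\kappa}\sum_k|\zeta_k|^2-\frac12\sum_{j<k}\omega(\zeta_j,\zeta_k).
\]
For large $N$ this is negative on a regular $N$-gon. The compactification
of $\{Q\leq0\}$ is then homotopy equivalent to a sphere of dimension
greater than $2nN$. Thus $1^N\in\cH_0(0^N)$ maps to zero in $\cH(\bc)$.

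Put $t_*=Na$, and choose $\ba$ of time $t-t_*$. By Lemma~\ref{lem:unit},
the map $\cH(\ba0^N)\to\cH(\ba\bc)$ is zero. Its target therefore embeds
in the relative homology, which is bounded by Lemma~\ref{lem:local}.
\end{proof}

Let $q$ be a nonzero critical point of $F_\ba$. We say that a class in
$\cH(\ba)$ is \emph{present at $q$} if its image in
$H_*(X(\ba),X(\ba)\setminus\{q\})$ is nonzero. By the Thom isomorphism, a
class with relative image $\hat z^k$ is present at every nonzero point of
the critical cone of $z^k$.

\begin{lemma}\label{lem:product}
Let $q_0,\ldots,q_s$ be critical points representing
$z^{k_0},\ldots,z^{k_s}$. Suppose that inserting these polygons into one
another gives a critical point $q$ representing $z^k$, where
$k=\sum_ik_i\neq0$ and $\nu(z^k)=\sum_i\nu(z^{k_i})$. If $e_i$ is present
at $q_i$ for every $i$, then the corresponding product of the $e_i$ is
present at $q$.
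\end{lemma}

\begin{proof}
Near $q$, choose Morse--Bott coordinates $(y_0,y_-,y_+)$ in which
$F=|y_+|^2-|y_-|^2$. The projection $\pi$ to $(y_0,y_-)$ identifies the
local homology of $\{F\leq0\}$ at $q$ with that of a Euclidean space. By
\eqref{eq:index}, its dimension is $d=2nN+\nu(z^k)$.

In the same way, the local homology at each $q_i$ is generated by a
smooth disk in the corresponding cone. The product of these disks is a
smooth disk $D\subset\{F\leq0\}$ through $q$, and the degree hypothesis
gives $\dim D=d$. Since $F\leq0$ on $D$, the Hessian is nonpositive on
$T_qD$. Hence $d\pi$ is injective on $T_qD$. Thus $\pi|_D$ is a local
diffeomorphism, and $D$ generates the local homology at $q$.
\end{proof}

\section{The cyclic action}\label{sec:smith}

The group $G=\Z/p$ acts on $X(\ba^p)$ by shifting the $p$ blocks. Its
fixed set is $X(\ba)$. Write $H_*^G$ for reduced Borel homology, and let
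$u$ generate $H^2(BG)$. We use the following standard facts for a pointed
compact finite-dimensional ANR $X$ whose fixed set is an ANR
\cite[Chapter~VII]{Bredon}.
\begin{enumerate}
\item[(S1)] The inclusion $X^G\subset X$ induces an isomorphism on
$H_j^G$ for large $j$.
\item[(S2)] $\dim\widetilde H_*(X^G)\leq\dim\widetilde H_*(X)$.
\item[(S3)] If equality holds in (S2), then
$\widetilde H_*(X)\to H_*^G(X)$ is injective, and cap product with $u$ is
surjective on $H_*^G(X)$.
\end{enumerate}
In particular, $b(pt)\geq b(t)$ for all $t\neq0$. Call $t$ \emph{formal}
if $b(t)=b(t/p)$, so that (S3) applies at time $t$.

Choose an open interval $I\subset(0,\infty)\setminus\cS$ on which $b=B$.
By (S2) and Lemma~\ref{lem:betti},
\begin{equation}\label{eq:regime}
 b(t)=B\text{ and }t\text{ is formal}
 \qquad\text{for all }t\in\pm p^lI,\quad l\geq1.
\end{equation}
These intervals are arbitrarily long.

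\subsection{Multiplicities prime to \texorpdfstring{$p$}{p}}

\begin{lemma}\label{lem:birth}
Let $z^k$ be good, with $p\nmid k$, and let $\ba$ be an adapted word of
time $t=kA_z$. If all times slightly below $t$ are formal, then
$\hat z^k$ is the relative image of a class in $\cH(\ba)$.
\end{lemma}

\begin{proof}
Decrease all letters equally to obtain $\ba'$. Then $G$ acts on the pair
$(X(\ba),X(\ba'))$. It rotates the critical circle of $z^k$ by $k/p$ of a
turn, so it acts freely there. The quotient map of this circle has degree
$p$. By the Thom isomorphism, $\hat z^k$ maps to zero in relative Borel
homology. Its boundary therefore maps to zero in $H_*^G(X(\ba'))$. By
(S3), this boundary is zero.
\end{proof}

\subsection{Descent of products}

Let $f\in\cH(\bb)$ have even degree. It defines two maps
\[
 m_f\colon\cH(\ba)\longrightarrow\cH(\ba\bb),\qquad
 m_f^{(p)}\colon\cH(\ba^p)\longrightarrow\cH\bigl((\ba\bb)^p\bigr).
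\]
The first is multiplication by $f$. The second inserts one copy of $f$
after each of the $p$ blocks. Both are defined using closed polygons for
$f$; the individual blocks of a polygon in $X(\ba^p)$ need not be closed.

\begin{proposition}\label{prop:descent}
Suppose that $p\tau(\ba)$ and $p\tau(\ba\bb)$ are formal. If
$m_f^{(p)}\neq0$, then $m_f\neq0$.
\end{proposition}

\begin{proof}
Write $C(\ba)$ for the reduced singular chains of $X(\ba)$, and choose a
cycle representing $f$. The shuffle product is associative and symmetric.
It gives chain maps $\varphi$ and $\Phi$ inducing $m_f$ and $m_f^{(p)}$,
and a commutative square of $G$-equivariant chain maps
\[
 \begin{array}{ccc}
 C(\ba)^{\otimes p}&\xrightarrow{\ \varphi^{\otimes p}\ }&
                         C(\ba\bb)^{\otimes p}\\[2pt]
 \big\downarrow&&\big\downarrow\\[2pt]
 C(\ba^p)&\xrightarrow{\quad\Phi\quad}&C\bigl((\ba\bb)^p\bigr).
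 \end{array}
\]
The vertical maps are concatenation. The map
$X(\ba)^{\wedge p}\to X(\ba^p)$ is a homeomorphism on fixed sets. By (S1)
and the Eilenberg--Zilber theorem, the left vertical map is an
isomorphism on Borel homology in large degrees.

Suppose that $m_f=0$. Choose a quasi-isomorphism
$\iota\colon\widetilde H_*(X(\ba))\to C(\ba)$. Then $\varphi\iota$ takes
values in boundaries, so it factors through an acyclic complex. The
$p$th tensor power of that complex is acyclic and has zero Borel
homology. Since $\iota^{\otimes p}$ is an equivariant quasi-isomorphism,
$\varphi^{\otimes p}$ vanishes on Borel homology.

The square now shows that $\Phi$ vanishes on Borel homology in large
degrees. It commutes with cap product with $u$, which is surjective on
its source. Hence it vanishes on Borel homology in every degree.
Injectivity in (S3), applied to the target, gives $m_f^{(p)}=0$.
\end{proof}

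\section{Dynamical convexity from a definite orbit}\label{sec:convexity}

We first show that every sublevel is a homology sphere. The index bound
then follows by tracking its dimension.

\subsection{An invertible iterate}

\begin{proposition}\label{prop:sphere}
Suppose that $\Sigma$ has a definite closed characteristic. For every
sufficiently large prime $p$, we have $b(t)=1$ for all $t>0$.
\end{proposition}

\begin{proof}
Rescale so that the definite orbit $x$ has period one. Choose an integer
$m>0$ with $0<\{m\theta_j\}<1/2$ for all $j$. Let $p$ be large enough
that Lemma~\ref{lem:definite} applies and
\[
 \delta:=\frac mp<\min\Bigl\{a_*,\frac{A_0}{r+1}\Bigr\}.
\]
In particular $m<p$. Choose $\eta>0$ with $p\eta<\min_j\{m\theta_j\}$.
For large $l$, Lemma~\ref{lem:definite} gives positive integers $k,k'$,
prime to $p$, such that
\[
 [k-1,k+1]\cup[k'-1,k'+1]\subset p^lI,\qquad
 0<\{-k\theta_j\}<\eta,\qquad 0<\{k'\theta_j\}<\eta.
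\]
We have $\{(pk+m)\theta_j\}=\{m\theta_j\}-p\{-k\theta_j\}$, and hence
\[
 \{(pk+m)\theta_j\}+p\{-k\theta_j\}+p\{k'\theta_j\}
   =\{m\theta_j\}+p\{k'\theta_j\}<1.
\]
By \eqref{eq:elliptic}, this gives
\begin{equation}\label{eq:additive}
 \nu(x^{pk+m})+p\,\nu(x^{-k})+p\,\nu(x^{k'})=\nu(x^{pk'+m}).
\end{equation}

Choose a word $\ba$ of time $k+\delta$ such that $\ba^p$ is adapted.
Choose adapted words $\bb_-$ and $\bb_+$ of times $-k$ and $k'$. The
multiplicities $pk+m$, $-k$ and $k'$ are prime to $p$, and the
corresponding times lie in the intervals \eqref{eq:regime}.
Lemma~\ref{lem:birth} therefore provides classes
\[
 e\in\cH(\ba^p),\qquad e_-\in\cH(\bb_-),\qquad e_+\in\cH(\bb_+)
\]
with relative images $\hat x^{pk+m}$, $\hat x^{-k}$ and $\hat x^{k'}$.
Put $f=e_-e_+$, which has even degree.

Take a critical polygon representing $x^{pk+m}$. After each of its $p$
blocks, insert the critical polygons for $x^{-k}$ and $x^{k'}$ that start
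at that vertex. The result is a closed chain for $(\ba\bb_-\bb_+)^p$,
representing $x^{pk'+m}$. By \eqref{eq:additive} and
Lemma~\ref{lem:product}, the class $m_f^{(p)}(e)$ is present at this
point. In particular it is nonzero.

The times $pk+m$ and $pk'+m$ lie in $p^{l+1}I$ and are formal. By
Proposition~\ref{prop:descent}, there is $\alpha\in\cH(\ba)$ with
$\alpha e_-e_+\neq0$. Consequently
\begin{equation}\label{eq:inverse}
 0\neq\alpha e_-\in\cH(\ba\bb_-),\qquad\tau(\ba\bb_-)=\delta.
\end{equation}

The interval $(k,k+A_0)$ contains at most $r$ points of $\cS$. It
therefore contains an interval $[s,s+\delta]$ that misses $\cS$. Let
$\bc$ be a word of time $s$. By \eqref{eq:inverse} and
Lemma~\ref{lem:betti}, the composition
\[
 \cH(\bc)\xrightarrow{\ e_-\cdot\ }\cH(\bb_-\bc)
         \xrightarrow{\ \alpha\cdot\ }\cH(\ba\bb_-\bc)
\]
is an isomorphism. Its source has dimension $B$, because $s\in p^lI$.
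Its middle term has time $s-k\in(0,A_0)$ and has dimension one. Hence
$B\leq1$. Finally, (S2) gives $b(t)\geq b(t/p^j)=1$ for large $j$.
\end{proof}

\subsection{The index bound}

\begin{proof}[Proof of \textup{(iii)}$\Rightarrow$\textup{(i)} in
Theorem~\ref{thm:main}]
Fix $p$ as in Proposition~\ref{prop:sphere}. Every positive time is then
formal. Let $D(t)$ be the degree in which $b_\nu(t)=1$, so that $D(t)=0$
for small $t>0$.

At a point $t\in\cS$, the relative group in Lemma~\ref{lem:local} has
dimension at most two. If no good iterate has period $t$, then $D$ does
not change. Otherwise there is exactly one such iterate $z^k$, of degree
$\nu$, and exactly one of its two classes has nonzero boundary. If that
class is $\check z^k$, then $D$ changes from $\nu-2$ to $\nu$. If it is
$\hat z^k$, then $D$ equals $\nu-1$ on both sides. Thus $D$ is
nondecreasing, and $D\geq0$.

A simple orbit $z$ is good, and Lemma~\ref{lem:birth} excludes the second
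alternative for it. Hence $\nu(z)\geq2$, that is, $\mu(z)\geq n+1$. By
\eqref{eq:iteration}, $\mu(z^{k+1})-\mu(z^k)\geq\mu(z)-(n-1)>0$ for
$k\geq1$. All positive iterates therefore have index at least $n+1$.
\end{proof}

\section{Index gaps}\label{sec:gaps}

Let $M_j$ be the number of good positive iterates of index $j$. By
\eqref{eq:mean}, an iterate of index at least $n-1$ has positive mean
index, and $M_j$ is finite for $j\geq n-1$. The next proposition combines
the index recurrence of \cite{LZ,GG} with Lemma~\ref{lem:birth}.

\begin{proposition}\label{prop:cover}
If $\Sigma$ has no definite closed characteristic, then $M_j=M_{j+2}$ for
every $j\geq n-1$.
\end{proposition}

\begin{proof}
Call $\hat\mu(z)/A_z$ the \emph{slope} of $z$ and of its iterates. Fix
$j\geq n-1$ and a slope $c>0$. It suffices to prove $M_j^c=M_{j+2}^c$,
where the superscript restricts the count to slope $c$. Choose $L$ so
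that the iterates in these two counts have period less than $L-1$, and
\begin{equation}\label{eq:L}
 c(L-t_*)>j+n+1.
\end{equation}
Choose an integer $L'$ with $L'A_0>L+1$.

We call $T$ an \emph{$\eta$-return} if every simple orbit $z$ has an even
integer $m_z$ such that $|T-m_zA_z|<\eta$, and $m_z$ times each rotation
number of $z$ is within $\eta$ of an integer. For small $\eta$, let $d_z$
be the integer nearest to $m_z\hat\mu(z)$. Formula \eqref{eq:iteration}
gives
\begin{equation}\label{eq:recurrence}
 \mu(z^{m_z+l})=d_z+\mu(z^l)\quad(0<|l|\leq L'),\qquad
 \mu(z^{m_z})\leq d_z+n-2.
\end{equation}
To check the inequality, note that $\mu(z^{m_z})-d_z$ is a sum of at most
$n-1$ signs. It equals $n-1$ only if $z$ is elliptic and all the
fractional parts $\{m_z\theta_i\}$ lie in $(0,\eta)$. Since $z$ is not
definite, it has a relation \eqref{eq:relation} with nonnegative
coefficients, which excludes this for small $\eta$. For small $\eta$ we
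also have $d_z=d$ for all orbits of slope $c$, where $|d-cT|<1$.

We next choose $p$ and $T$. Take an $\eta/2$-return $T_0$ whose integers
$m_z^0$ all exceed $L'$, and an odd prime $p>\max_zm_z^0+L'$. The
$\eta/2$-returns whose integers are all divisible by $p$ have bounded
gaps, by recurrence of a linear flow on a torus. Adding one of them to
$T_0$, we obtain arbitrarily large $\eta$-returns $T$ such that
$[T-L,T+L]$ lies in one of the intervals \eqref{eq:regime}. Every iterate
with period in $[T-L,T+L]$ has the form $z^{m_z+l}$ with $|l|\leq L'$,
and its multiplicity is prime to $p$.

Consider a level $t$ in this interval that carries $g$ good iterates.
Its relative group has dimension $2g$. Since $b$ is constant, the
boundary map has rank $g$. By Lemma~\ref{lem:birth}, its kernel is
exactly the span of the $g$ classes $\hat z^k$. The jump of $b_\nu$ at $t$
is therefore the number of these iterates of degree $\nu$, minus the
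number of degree $\nu+2$.

Put $\nu=d+j+1-n$. For large $T$, iterates of slope different from $c$
and period within $L+t_*$ of $T$ have degrees far from $\nu$. By
\eqref{eq:mean}, \eqref{eq:L} and Lemma~\ref{lem:bounded}, we have
$b_\nu(T\pm L)=0$. The jumps of $b_\nu$ on $(T-L,T+L]$ thus sum to zero.
This interval contains equally many good iterates of index $d+j$ and of
index $d+j+2$, all of slope $c$.

By \eqref{eq:recurrence}, an iterate $z^{m_z+l}$ of slope $c$ with
$l\leq0$ has index less than $d+n-1$; for $l<0$ we use \eqref{eq:mean}.
For $l>0$, it has index $d+\mu(z^l)$, and it is good exactly when $z^l$
is good. The two numbers are therefore $M_j^c$ and $M_{j+2}^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have proved that (iii) implies (i), and (i) clearly implies (ii).
Suppose that (iii) fails. Propositions~\ref{prop:complex}
and~\ref{prop:cover} give $M_{n-1}=M_{n+1}\geq1$.

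Suppose also that $M_{n-2}=0$. The part of the complex in
Proposition~\ref{prop:complex} lying in degrees at least $n-1$ is then a
direct summand. Its homology in degree $n-1$ vanishes, so
$M_n\geq M_{n-1}$. The Morse inequality ending in degree $n-1+2k$,
together with Proposition~\ref{prop:cover}, gives
\[
 (k+1)M_{n-1}-kM_n\geq k.
\]
Thus $M_{n-1}\geq k$ for every $k$, which is impossible. Both $n-1$ and
$n-2$ are therefore indices of good orbits, and (ii) fails.
\end{proof}

\section{The non-resonant case}\label{sec:nonresonant}

To prove Theorem~\ref{thm:nonresonant}, it remains to exclude alternating
orbits and to identify the rotation numbers. We read both from the index
sequences. Put $\psi(y)=\frac12-\{y\}$.

\begin{lemma}\label{lem:sawtooth}
Let $\alpha_1,\ldots,\alpha_s\in\R/\Z$ be irrational, with
$\alpha_i\neq\pm\alpha_j$ for $i\neq j$. The sequences
$(\psi(m\alpha_i))_{m\geq1}$ are linearly independent.
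\end{lemma}

\begin{proof}
By equidistribution and the Fourier expansion of $\psi$, the mean of
$\psi(m\alpha)e^{-2\pi im\beta}$ is $1/(2\pi ik)$ if $\beta=k\alpha$ for
an integer $k\neq0$, and is zero otherwise. Among the $\alpha_i$ that
occur in a linear relation, there is one that is not an integer multiple
of another. Otherwise a cycle would give $\alpha_i=K\alpha_i$ with
$|K|\geq2$, contrary to irrationality. Taking $\beta$ to be this
$\alpha_i$ shows that its coefficient is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonresonant}]
Suppose that there are finitely many simple orbits. By
Theorem~\ref{thm:main}, $\Sigma$ is dynamically convex, so
Proposition~\ref{prop:CGG} applies. Let $x_1,\ldots,x_n$ be the
non-alternating simple orbits, with $x_1$ non-resonant, and put
$\omega_i=1/A_{x_i}$. Let $\eta_l$ be the reciprocal periods of the
alternating simple orbits. The ratio of any two of these numbers is
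irrational, since distinct iterates have distinct periods.

Counting the good iterates up to $x_i^m$ gives
\[
 \mu(x_i^m)=n-1+2m
 +2\sum_{j\neq i}\Bigl\lfloor\frac{m\omega_j}{\omega_i}\Bigr\rfloor
 +2\sum_l\Bigl(\Bigl\lfloor\frac{m\eta_l}{\omega_i}\Bigr\rfloor
              -\Bigl\lfloor\frac{m\eta_l}{2\omega_i}\Bigr\rfloor\Bigr).
\]
Let $\theta_{ik}$ be the rotation numbers of $x_i$. Compare this formula
with \eqref{eq:iteration}, using $2\lfloor y\rfloor+1=2y+2\psi(y)$. The
linear parts agree, and hence so do the bounded parts. By
Lemma~\ref{lem:sawtooth}, every odd function $g$ on $\R/\Z\omega_i$
satisfies
\begin{equation}\label{eq:weights}
 \sum_kg(\theta_{ik}\omega_i)=\sum_{j\neq i}g(\omega_j)
      +\sum_l\bigl(g(\eta_l)-g(\eta_l/2)\bigr).
\end{equation}

Regard $R_i=\R/\Q\omega_i$ as a vector space over $\Q$. For a line
$\Lambda\subset R_i$, choose an isomorphism $\Lambda\cong\Q$. We apply
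\eqref{eq:weights} to two functions that vanish outside $\Lambda$: the
sign on $\Lambda$, and the coordinate on $\Lambda$. For the sign, the
last sum in \eqref{eq:weights} vanishes.

By non-resonance, the $n-1$ elements $\theta_{1k}\omega_1$ are
independent in $R_1$. The sign function shows that each of their lines
contains some $\omega_j$ with $j\neq1$. Thus $\omega_1,\ldots,\omega_n$
are rationally independent.

Now fix any $i$. The sign function shows that each of the $n-1$ lines
spanned in $R_i$ by the $\omega_j$, $j\neq i$, contains some
$\theta_{ik}\omega_i$. There are at most $n-1$ such elements, so none
lies on any other line. On every other line, the coordinate function
then shows that the $\eta_l$ on that line sum to zero in $R_i$.

Put $\Pi_{ij}=\Q\omega_i+\Q\omega_j$. Let $\sigma_i$ be the sum of the
$\eta_l$ that lie in none of the planes $\Pi_{ij}$ with $j\neq i$. We
have shown that $\sigma_i\in\Q\omega_i$. Each $\eta_l$ lies in at most
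one of all the planes $\Pi_{jk}$. Let $\sigma$ be the sum of those that
lie in no plane, and $\sigma'$ the sum of the others. The difference
$\sigma_i-\sigma$ is a combination of the $\omega_j$ with $j\neq i$.
Hence $\sigma$ lies in the span of $\omega_1,\ldots,\omega_n$, and its
$\omega_i$-component is $\sigma_i$. It follows that
\[
 \sigma=\sum_i\sigma_i=n\sigma+(n-2)\sigma'.
\]
All the $\eta_l$ are positive and $n\geq3$, so there are no alternating
orbits. Thus $\Sigma$ has exactly $n$ simple closed characteristics.

The right side of \eqref{eq:weights} now has $n-1$ terms, at points that
are distinct even up to sign. The left side has at most $n-1$ terms. The
rotation numbers of $x_i$ are therefore exactly $\omega_j/\omega_i$
modulo $\Z$, for $j\neq i$. These are the rotation numbers of the $i$th
axis of the ellipsoid with periods $1/\omega_1,\ldots,1/\omega_n$.
\end{proof}

\begin{thebibliography}{99}

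\bibitem{Allais} S.~Allais, On the Hofer--Zehnder conjecture on
$\C\mathrm P^d$ via generating functions, with an appendix by
E.~Shelukhin, \emph{Internat. J. Math.} 33 (2022).

\bibitem{Bredon} G.~E.~Bredon, \emph{Introduction to Compact
Transformation Groups}, Academic Press, 1972.

\bibitem{CGG20} E.~\c{C}ineli, V.~L.~Ginzburg, and B.~Z.~G\"urel,
Pseudo-rotations and holomorphic curves, \emph{Selecta Math.} 26 (2020).

\bibitem{CGG24} E.~\c{C}ineli, V.~L.~Ginzburg, and B.~Z.~G\"urel, Closed
orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity
conjectures, arXiv:2410.13093.

\bibitem{CGG26a} E.~\c{C}ineli, V.~L.~Ginzburg, and B.~Z.~G\"urel,
Filtered symplectic homology and closed Reeb orbits, arXiv:2606.13372.

\bibitem{CGG26b} E.~\c{C}ineli, V.~L.~Ginzburg, and B.~Z.~G\"urel, On the
Hofer--Zehnder conjecture for Reeb flows without symmetry,
arXiv:2611.17542.

\bibitem{Clarke} F.~H.~Clarke, A classical variational principle for
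periodic Hamiltonian trajectories, \emph{Proc. Amer. Math. Soc.} 76
(1979).

\bibitem{CGHP} D.~Cristofaro-Gardiner, M.~Hutchings, and D.~Pomerleano,
Torsion contact forms in three dimensions have two or infinitely many
Reeb orbits, \emph{Geom. Topol.} 23 (2019).

\bibitem{Deutsch} A.~Deutsch, Torsion phenomena in symplectic capacities
via Clarke duality, arXiv:2611.20238.

\bibitem{DLLW} H.~Duan, H.~Liu, Y.~Long, and W.~Wang, Generalized common
index jump theorem with applications to closed characteristics on
star-shaped hypersurfaces and beyond, arXiv:2205.07082.

\bibitem{GG} V.~L.~Ginzburg and B.~Z.~G\"urel, Lusternik--Schnirelmann
theory and closed Reeb orbits, \emph{Math. Z.} 295 (2020).

\bibitem{Givental} A.~B.~Givental, Nonlinear generalization of the Maslov
index, \emph{Adv. Soviet Math.} 1 (1990).

\bibitem{GH} M.~Goresky and N.~Hingston, Loop products and closed
geodesics, \emph{Duke Math. J.} 150 (2009).

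\bibitem{GK} J.~Gutt and J.~Kang, On the minimal number of periodic
orbits on some hypersurfaces in $\R^{2n}$, \emph{Ann. Inst. Fourier} 66
(2016).

\bibitem{Long} Y.~Long, \emph{Index Theory for Symplectic Paths with
Applications}, Birkh\"auser, 2002.

\bibitem{LZ} Y.~Long and C.~Zhu, Closed characteristics on compact convex
hypersurfaces in $\R^{2n}$, \emph{Ann. of Math.} 155 (2002).

\bibitem{Seidel} P.~Seidel, The equivariant pair-of-pants product in
fixed point Floer cohomology, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{SW} P.~Seidel and N.~Wilkins, Covariant constancy of quantum
Steenrod operations, \emph{J. Fixed Point Theory Appl.} 24 (2022).

\bibitem{Shelukhin} E.~Shelukhin, On the Hofer--Zehnder conjecture,
\emph{Ann. of Math.} 195 (2022).

\bibitem{ShZ} E.~Shelukhin and J.~Zhao, The $\Z/(p)$-equivariant
product-isomorphism in fixed point Floer cohomology,
\emph{J. Symplectic Geom.} 19 (2021).

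\bibitem{Theret} D.~Th\'eret, A Lagrangian camel,
\emph{Comment. Math. Helv.} 74 (1999).

\bibitem{Viterbo} C.~Viterbo, Intersection de sous-vari\'et\'es
lagrangiennes, fonctionnelles d'action et indice des syst\`emes
hamiltoniens, \emph{Bull. Soc. Math. France} 115 (1987).

\end{thebibliography}

\end{document}
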